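\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newtheorem{problem}{Problem}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pf}[1]{\Pi_{\mathrm{fin}}^{(#1)}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\Loss}{\mathrm{Loss}}
\newcommand{\Dig}{\mathrm{Dig}}

\title{On the arithmetic structure of the set of finite Tur\'an densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Grosu showed that the Tur\'an densities of finite families of $r$-graphs form a semigroup. We prove that they are closed under a much larger class of operations, which answers one of his questions.

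We then determine all such densities. A number in $[0,1]$ is the Tur\'an density of a finite family of uniform hypergraphs if and only if it can be approximated from below to $k$ binary digits in nondeterministic time $2^{O(k)}$. In particular these numbers form a semiring, and every algebraic number in $[0,1]$ is among them.

Finally, for each $r\ge3$, every polynomial-time computable number that is close enough to $1$, or lies in $[Cr!/r^r,1]$, is the density of a finite family of $r$-graphs. Here $C$ is an absolute constant.
\end{abstract}

\tableofcontents

\section{Introduction}

For a family $\cF$ of $r$-graphs, let $\mathrm{ex}(n,\cF)$ be the largest number of edges in an $\cF$-free $r$-graph on $n$ vertices. The ratio $\mathrm{ex}(n,\cF)/\binom nr$ decreases to a limit $\pi(\cF)$, the \emph{Tur\'an density} of $\cF$. We write $\Pi_\infty^{(r)}$ for the set of all these limits, and $\Pf r$ for the set of those given by finite families. Both sets are known for $r\le2$. We recall what is known for $r\geq3$.

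On the topological side, Erd\H os \cite{E} showed that no density lies in $(0,r!/r^r)$, and Frankl and R\"odl \cite{FR} found the first non-jumps. Pikhurko \cite{P1} proved that $\Pi_\infty^{(r)}$ is the closure of $\Pf r$. Liu and Pikhurko \cite{LP2} recently showed that it contains an interval $[1-\delta_r,1]$, and Chen and Liu (see \cite{XY}) that it equals $\{0\}\cup[r!/r^r,1]$ for large $r$. These results do not say which numbers belong to the countable set $\Pf r$.

On the algebraic side, $\Pf r$ contains irrational numbers \cite{BT,P1} and numbers of arbitrarily large degree \cite{LP1}. Xiao and Yang \cite{XY} showed that every real number field is generated by a density, even by that of a single $r$-graph. Li, Liu and Liu (see \cite{LL}) constructed finite families of transcendental density and proved that comparison with a rational number is undecidable. Li and Liu \cite{LL} extended the undecidability to single $3$-graphs, and characterised the densities of effectively enumerated families. The basic structural result is the main theorem of Grosu \cite{G}: $\Pf r$ is closed under
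\[
\alpha\oplus_r\beta=1-\bigl((1-\alpha)^{-1/(r-1)}+(1-\beta)^{-1/(r-1)}\bigr)^{1-r}.
\]

Our first result generalises this. A \emph{profile} is a vector $s$ of non-negative integers; $\binom rs$ is the multinomial coefficient, $x^s=\prod x_i^{s_i}$, and $\Delta_n\subset\mathbb R^n$ is the simplex of probability vectors.

\begin{theorem}\label{thm:local}
Let $r\ge2$. For each profile $s=(s_1,\dots,s_n)$ with sum $r$, let $c_s$ be a number of one of the forms
\[
\alpha,\qquad\alpha\beta,\qquad\alpha+\beta-\alpha\beta,
\]
where $\alpha\in\Pf{s_i}$, $\beta\in\Pf{s_j}$, $i\ne j$ and $s_i,s_j\ge1$. All these choices may depend on $s$. Then
\[
\max_{x\in\Delta_n}\sum_sc_s\binom rsx^s\in\Pf r.
\]
\end{theorem}

The coefficients $0$ and $1$ are always allowed. Grosu's theorem is the case $n=2$, $c_{(r,0)}=\alpha$, $c_{(0,r)}=\beta$, with all other coefficients $1$. Question~2 of \cite{G} asks whether his three other operations, $*$, $\circ$ and $\mathfrak j$, also preserve densities of finite families. They do.

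\begin{corollary}
Let $r,s\ge1$, $\alpha\in\Pf r$, $\beta\in\Pf s$ and $p=\binom{r+s}r r^rs^s/(r+s)^{r+s}$. Then $\alpha\beta p$ and $(\alpha+\beta-\alpha\beta)p$ belong to $\Pf{r+s}$. If $r\ge2$, then $\bigl(\frac{r-1}{r-\alpha}\bigr)^{r-1}\in\Pf r$.
\end{corollary}
\begin{proof}
For the first two numbers let only $c_{(r,s)}$ be non-zero. For the third, maximise $\alpha x_1^r+rx_1^{r-1}x_2$.
\end{proof}

Grosu looked for such operations in the hope that a ring-like structure would reveal which numbers are densities. If the uniformity is allowed to vary, this question has a complete answer.

\begin{definition}
Let $c\ge1$ be an integer. A real number $\alpha$ is \emph{$c$-certifiable} if some nondeterministic Turing machine, on input $k$, runs for $O(2^{ck})$ steps, outputs a dyadic rational $q\le\alpha$ on every branch, and outputs some $q\ge\alpha-2^{-k}$ on at least one branch. It is \emph{certifiable} if it is $c$-certifiable for some $c$.
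\end{definition}

The following is our main result.

\begin{theorem}\label{thm:global}
For $\alpha\in[0,1]$ the following statements are equivalent:
\begin{enumerate}
\item[(i)] $\alpha\in\Pf r$ for some $r\ge2$.
\item[(ii)] $\alpha\in\Pf r$ for all sufficiently large $r$.
\item[(iii)] $\alpha$ is certifiable.
\end{enumerate}
\end{theorem}

It is in the spirit of the characterisations of first-order spectra by Jones and Selman \cite{JS}, and of entropies of shifts of finite type by Hochman and Meyerovitch \cite{HM}. It also gives the semiring structure sought in \cite{G}, for all uniformities taken together.

\begin{corollary}
The set $U=\bigcup_{r\ge2}\Pf r$ is closed under every polynomial-time computable Lipschitz function $f:[0,1]^n\to[0,1]$ that is nondecreasing in each argument. In particular it is closed under real multiplication and under every $\oplus_r$, and it is a commutative semiring under $\oplus_2$ and $\alpha\otimes_2\beta=\alpha+\beta-\alpha\beta$.
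\end{corollary}
\begin{proof}
Run the machines of the arguments on input $k+O(1)$, replace negative outputs by $0$, evaluate $f$ and round down. The map $\alpha\mapsto1/(1-\alpha)$ turns $\oplus_2$ and $\otimes_2$ into addition and multiplication.
\end{proof}

We also have results for a fixed uniformity. A number is \emph{polynomial-time computable} if it can be approximated within $2^{-k}$ in deterministic time $k^{O(1)}$. All real algebraic numbers have this property, as do $1/e$ and $\log2$, and it implies $1$-certifiability.

\begin{theorem}\label{thm:fixed}
\begin{enumerate}
\item[(a)] For every $r\ge3$ there is $\delta_r>0$ such that $\Pf r$ contains every polynomial-time computable number in $[1-\delta_r,1]$.
\item[(b)] For every $c$ there is $C$ such that, for all $r\ge3$, the set $\Pf r$ contains every $c$-certifiable number in $[Cr!/r^r,1]$.
\end{enumerate}
\end{theorem}

By the theorem of Erd\H os, the range in (b) is best possible up to the value of $C$. To our knowledge, it was not previously known that $\Pf r$ contains all rational points of some non-degenerate interval. We do not obtain an exact description of $\Pf r$ for any single $r\ge3$.

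Section 2 fixes the notation. Section 3 gives a way of passing from coloured to ordinary hypergraphs, and Section 4 uses it to prove Theorem~\ref{thm:local}. Section 5 contains the main construction. Theorems~\ref{thm:global} and~\ref{thm:fixed} are deduced in Section 6, and Section 7 lists open problems.

\section{Notation}

A \emph{weighting} of an $r$-graph $G$ is a probability vector $x$ on $V(G)$. We put
\[
p_G(x)=r!\sum_{e\in E(G)}\prod_{v\in e}x_v,\qquad \deg_x(v)=\frac1r\frac{\partial p_G}{\partial x_v}(x).
\]
Thus $p_G(x)$ is the probability that $r$ independent samples form an edge, and $\deg_x(v)$ is the probability that $r-1$ samples form an edge with $v$. The \emph{Lagrangian} $\lambda(G)$ is the maximum of $p_G$. At an optimal weighting every vertex of positive weight has degree $\lambda(G)$.

For a class $\cC$ we let $\lambda(\cC)=\sup_{G\in\cC}\lambda(G)$, with $\sup\emptyset=0$. A class of $r$-graphs is \emph{local} if it is defined by finitely many forbidden subgraphs. We use the same word for $r$-graphs whose vertices are coloured from a fixed finite set; the forbidden subgraphs are then coloured too.

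For a fixed number of variables, the solvability of a system of rational polynomial inequalities over $\mathbb R$ can be decided in time polynomial in the degrees and the size of the system \cite{R}. By bisection, the maximum of a rational function on a fixed rational polytope, where its denominator is positive, can therefore be found to $k$ digits in polynomial time.

Finally, if $\alpha$ is $c$-certifiable and $f$ is nondecreasing, Lipschitz and polynomial-time computable near $\alpha$, then $f(\alpha)$ is $c$-certifiable.

\section{The Colouring Principle}

The first lemma is standard; see \cite{FR,M} and \cite[Section 2]{LL}.

\begin{lemma}\label{lem:lag}
For $r\ge2$, $\Pf r$ is the set of values $\lambda(\cC)$, where $\cC$ is a local class of $r$-graphs. For $r\ge1$ and $\alpha\in\Pf r$, there is a local class $\cC_\alpha$ with $\lambda(\cC_\alpha)=\alpha$ that contains all edgeless $r$-graphs and, for each $n\ge r$, an $n$-vertex $r$-graph with at least $\alpha\binom nr$ edges.
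\end{lemma}
\begin{proof}
Let $\alpha=\pi(\cF)$, where we may assume that every member of $\cF$ has an edge. Let $\cC_\alpha$ be obtained by forbidding all homomorphic images of members of $\cF$. This does not change the Tur\'an density \cite[Section 2]{K}. As $\cC_\alpha$ is closed under blow-ups, it has the required properties.

Conversely, let $\cC$ be defined by forbidden graphs of order at most $h$. Call a set of vertices \emph{covered} if each of its pairs lies in an edge. Let $\cC^*$ consist of the $r$-graphs in which every covered set of size at most $h$ induces a member of $\cC$. This class is local and contains all blow-ups of members of $\cC$. An optimal weighting of minimal support has covered support, since $p_G$ is linear when weight moves between two vertices in no common edge. Hence $\lambda(\cC^*)\le\lambda(\cC)$, and the family defining $\cC^*$ has Tur\'an density $\lambda(\cC)$.
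\end{proof}

In particular every Lagrangian lies in $\Pf r$, as was shown in \cite{P1}. The next lemma replaces the rigidity and stability arguments of \cite{G}. Related ways of removing labels by bounded witnesses appear in \cite{LL,XY}. Given a class $\cD$ of coloured $r$-graphs, a colouring is \emph{valid} if it produces a member of $\cD$.

\begin{lemma}[The Colouring Principle]\label{lem:col}
Let $r\geq2$, let $\cD$ be a local class of coloured $r$-graphs and let $\lambda=\lambda(\cD)$. Suppose that the following holds for some $\eta>0$.
\begin{itemize}
\item[(R)] If $p_H(y)>\lambda-\eta$ and $\deg_y(v)>\lambda-\eta$, then any two valid colourings of $H$ that agree on the support of $y$ agree at $v$.
\end{itemize}
Then $\lambda\in\Pf r$.
\end{lemma}
\begin{proof}
Let there be $N$ colours, and let the forbidden graphs have order at most $h$. For a constant $M$ chosen below, let $\cC$ consist of the $r$-graphs all of whose subgraphs on at most $M$ vertices have valid colourings. It is local and $\lambda(\cC)\ge\lambda$, so it suffices to prove equality. Suppose that $G\in\cC$ and $\lambda(G)>\lambda$. Take an optimal weighting $x$ and delete the vertices of weight zero. We obtain a contradiction by colouring $G$ validly.

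For a sequence $A$ of $t$ vertices, let $y_A$ be its empirical distribution. Say that $A$ \emph{fixes} $v$ if $p_G(y_A)$ and $\deg_{y_A}(v)$ both exceed $\lambda-\eta$. Draw the entries of $A$ independently from $x$. Both quantities have mean at least $\lambda(G)-r^2/t$. They have variance at most $r^2/t$, since one entry changes them by at most $r/t$. So $A$ fixes a given $v$ with probability $1-O(1/t)$, uniformly in $G$ and $v$.

Choose $t$ so that this probability is at least $2/3$, and then $T$ so that for length $T$ it is at least $1-1/(3t)$. Some $A$ of length $T$ fixes all vertices outside a set of weight at most $1/(3t)$. Consequently, for every $v$ there is a sequence $B_v$ of length $t$ that fixes $v$ and whose entries are fixed by $A$. By two applications of (R), the colour of $v$ in a valid colouring of $G[A\cup B_v\cup\{v\}]$ is determined by the colours on $A$.

For each colouring $\chi$ of $A$, let $\bar\chi(v)$ be this colour, or an arbitrary colour if $\chi$ has no such extension. Suppose that no $\bar\chi$ is valid on $G$, and choose a set $X_\chi$ of at most $h$ vertices on which $\bar\chi$ is not valid. The union of $A$ and all sets $B_v\cup\{v\}$ with $v\in\bigcup_\chi X_\chi$ has at most $M:=T+N^Th(t+1)$ vertices. It therefore has a valid colouring. If $\chi$ is its restriction to $A$, then it agrees with $\bar\chi$ on $X_\chi$, which is impossible.
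\end{proof}

\section{The local structure}

In this section we prove Theorem~\ref{thm:local}. Let $P$ be the polynomial in the statement and $\lambda$ its maximum. By passing to a minimal face of $\Delta_n$ on which $\lambda$ is attained, we may assume that every maximiser has positive coordinates.

We define a local class $\cD$ with colours $1,\dots,n$ by one condition for each profile $s$. It concerns only the edges $e$ having $s_l$ vertices of colour $l$ for each $l$. Write $e_l$ for the set of these vertices.
\begin{itemize}
\item If $c_s=\alpha$, the sets $e_i$ must form a member of $\cC_\alpha$.
\item If $c_s=\alpha\beta$, the sets $e_j$ must in addition form a member of $\cC_\beta$.
\item If $c_s=\alpha+\beta-\alpha\beta$, put $G_f=\{e_j:e_i=f\}$. The sets $f$ with $G_f\notin\cC_\beta$ must form a member of $\cC_\alpha$.
\end{itemize}
Let $y$ be any non-negative vector on the vertices of a member of $\cD$, let $X_l$ be the total weight of colour $l$, and let $p_s(y)$ be the contribution of the edges of profile $s$. Sampling from each colour separately gives
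\begin{equation}\label{eq:prof}
p_s(y)\le c_s\binom rsX^s.
\end{equation}
In the third case this holds because the probability of obtaining an edge is at most $\alpha+(1-\alpha)\beta$.

To approach equality for all $s$ at once, take large colour classes with equal weights inside each. For each $s$, place the dense graphs $H\in\cC_\alpha$ and $H'\in\cC_\beta$ of Lemma~\ref{lem:lag} on colours $i$ and $j$. Take the sets $e$ of profile $s$ with, respectively, $e_i\in H$; both $e_i\in H$ and $e_j\in H'$; at least one of these. Hence $\lambda(\cD)=\lambda$.

It remains to verify (R). Suppose that it fails for some $\eta$, with $v$ receiving colours $i\ne j$. For a profile $u$ with sum $r-1$, let $q_u$ be the probability that $r-1$ samples from $y$ have profile $u$ and form an edge with $v$. This does not depend on which of the two colourings is used. Write $u+i$ for $u$ with its $i$-th entry increased by one.

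Each inequality \eqref{eq:prof} is within $\eta$ of equality, because their sum is. Colour $v$ with $i$ and increase its weight by $\sqrt\eta$. This increases $p_{u+i}$ by $r\sqrt\eta\,q_u$, and \eqref{eq:prof} still holds. Therefore
\[
q_u\le c_{u+i}\binom{r-1}uX^u+O(\sqrt\eta),
\]
and the same is true for $j$. If (R) fails for every $\eta$, a limit along a subsequence gives a maximiser $X$ and colours $i\ne j$ with
\[
\lambda\le\sum_u\min\{c_{u+i},c_{u+j}\}\binom{r-1}uX^u.
\]
As $X$ is an interior maximiser, $\sum_uc_{u+l}\binom{r-1}uX^u=\frac1r\partial_lP(X)=\lambda$ for every $l$. Hence $c_{u+i}=c_{u+j}$ for all $u$, that is, $\partial_iP=\partial_jP$ identically. Moving all the weight of $j$ to $i$ gives a maximiser with a zero coordinate. This contradiction proves (R), and Lemma~\ref{lem:col} completes the proof.\qed

\section{An interval of densities}

This section is devoted to the following statement.

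\begin{proposition}\label{prop:int}
\begin{enumerate}
\item[(a)] There is a non-degenerate interval $I\subset(0,1)$ whose polynomial-time computable members lie in $\Pf3$.
\item[(b)] For every $c$ there are $r$ and a non-degenerate interval $I\subset(0,1)$ whose $c$-certifiable members lie in $\Pf r$.
\end{enumerate}
\end{proposition}

We perturb a complete multipartite hypergraph, as in \cite{FR}. The perturbation contains a tree that encodes a sequence of digits, and the resulting Lagrangians fill an interval because the tails overlap, as they do in \cite{LP2}. A computation checks that the digits are not too large. It is enforced by forbidden subgraphs and by the cost of missing edges, as in \cite{LL}.

Two further ideas are needed to reach a prescribed value. We store the computation in balanced cuts, so that its content has no effect on the density. In (b) the computation is so long that a single missing edge costs too little, and we make it robust by a probabilistically checkable proof.

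In case (a) let $m=0$ and $B=2$. In case (b) let $m=60c$ and let $B\ge16$ be a power of two. Set
\[
r=m+3,\qquad K=16B,\qquad D=2K^2,\qquad\gamma=6/K,\qquad\theta=1/(2K).
\]
We require
\begin{equation}\label{eq:const}
32^{-m}\theta^6>\gamma^{24}.
\end{equation}
This is true in (a), and in (b) we choose $B$ large enough for it to hold.

\subsection{The frame}

The colours $V_0,\dots,V_{m+1},Z$ are called \emph{parts}, and their vertices \emph{atoms}. A \emph{row} is a tuple $w\in(V_1\cup Z)\times V_2\times\dots\times V_{m+1}$. A \emph{type} is a pair $(\ell,i)$ with \emph{label} $\ell\in\{0,\dots,B\}$ and \emph{phase} $i\in\mathbb Z_3$. We fix pairwise disjoint sets of further colours:
\begin{itemize}
\item $K^3$ \emph{mass sets} of size $r-2$;
\item for each type, $K^2$ sets of size $r-2$ if its label is positive, and one such set if its label is $0$;
\item one \emph{marking set} of size $r-1$.
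\end{itemize}
The $n_0$ colours mentioned so far are \emph{special}. We add more colours to reach a total of $N$, which is large in terms of $m$ and $B$ only. A \emph{transversal} of a set of colours consists of one vertex of each. Only the following edges are allowed.
\begin{itemize}
\item[(E1)] Two atoms of one part, with a transversal of a mass set or of a set of some type.
\item[(E2)] One atom with a transversal of the marking set.
\item[(E3)] A row with two atoms of $V_0$.
\item[(E4)] Any other set of $r$ vertices of distinct colours.
\end{itemize}
For a weighting, $a\in\Delta_N$ denotes the vector of total weights of the colours. Put
\[
\phi=\prod_{j<r}(1-j/N),\qquad\Omega=\{a\in\Delta_N:|Na_i-1|\le1/(100r)\text{ for all }i\}.
\]

\begin{lemma}\label{lem:frame}
Let $\cD$ be a class of coloured $r$-graphs with only these edges. If $G\in\cD$ and $p_G(x)>\phi-N^{-5/2}$, then $a\in\Omega$. If $\lambda(\cD)\ge\phi-\frac12N^{-5/2}$, then (R) holds with $\eta=N^{-3}$.
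\end{lemma}
\begin{proof}
The asymptotics here refer to $N\to\infty$. No edge has three vertices of one colour, so $p_G(x)\le1-\|a\|_\infty^3$ and $\|a\|_\infty=o(1)$. Let $\delta$ be the Euclidean distance from $a$ to the uniform vector. By Maclaurin's inequality, comparing the elementary symmetric polynomials of degrees $r$ and $2$, the edges with distinct colours contribute at most $\phi(1-\delta^2)$. The others use only special colours and contribute at most $(n_0\|a\|_\infty)^r=o(N^{-2}+\delta^2)$. Hence $\delta=o(1/N)$ and $a\in\Omega$.

In the situation of (R) we thus have $a\in\Omega$. Suppose that $v$ receives colours $i\ne j$. An $(r-1)$-set in the support that forms an edge with $v$ either uses only special colours, or has distinct colours different from $i$ and $j$. As $a_i+a_j\ge3/(2N)$,
\[
\deg_y(v)\le\Bigl(1-\frac3{2N}\Bigr)^{r-1}\prod_{l<r-1}\Bigl(1-\frac l{N-2}\Bigr)+O(N^{-2})=\phi-\frac{r-1}{2N}+O(N^{-2}).
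\]
This is less than $\lambda(\cD)-\eta$.
\end{proof}

\subsection{The trees}

Two atoms form a \emph{bond} of a given type if they lie in an edge (E1) that uses a set of this type. An atom is \emph{marked} if it lies in an edge (E2). We call $v$ an \emph{$\ell$-child} of $u$, and write $v=u.\ell$, if $uv$ is a bond of type $(\ell,i)$ and $u$ is marked or meets a bond of phase $i-1$. We impose the following local conditions.
\begin{itemize}
\item[(T1)] Each part has at most one marked atom, and all bonds at it have phase $0$. A bond has only one type. Its label is positive in $V_j$, and is $0$ or $1$ in $Z$.
\item[(T2)] An atom meets at most one bond of each type with positive label, and at most $D$ bonds of label $0$.
\item[(T3)] If $v$ is an $\ell$-child of $u$ through a bond of phase $i$, then all other bonds at $v$ have phase $i+1$, and there are none if $\ell=0$.
\end{itemize}
By induction on the distance from the marked atom, its component is a rooted tree, with the children just defined, in which bonds from depth $j$ to depth $j+1$ have phase $j\bmod3$.

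In $V_j$ this is a subtree of the full $B$-ary tree $T$. We number the vertices of $T$ by $\mathbb N=\{0,1,\dots\}$, giving the root the number $0$ and the $\ell$-child of $n$ the number $Bn+\ell$. Atoms in this subtree are identified with their numbers.

In $Z$ it is a subtree of $T_d$, where $d\in\{0,\dots,D\}^{\mathbb N}$ and $T_d$ is a path $z_0z_1\dots$ of label $1$ with $d_j$ leaves of label $0$ attached to $z_j$. We take $d_j$ to be the actual number of $0$-children of $z_j$, and $d_j=0$ if $z_j$ is absent.

Fix $a\in\Omega$. The weight of a set of colours is the product of their weights. Let $\mu$ be the total weight of the mass sets, and let $b\mu$ be the weight of the marking set. Give each bond the total weight of the sets of its type, divided by $\mu$. Up to factors in $[0.9,1.1]$, a bond has weight $1/K$ if its label is positive and $1/K^3$ otherwise, and $b$ is $1/(K^3N)$.

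Let $A$ be the weighted adjacency matrix of the bonds in a part $W$. By (T2) its row sums are at most $1/4$, and in $Z$ they are at most $\gamma$. The edges (E1) and (E2) belonging to $W$ contribute at most
\[
\frac{r!\mu}2\bigl(a_W^2+Q_W(x)\bigr),\qquad\text{where }Q_W(x)=2bx_o-\langle x,(\mathrm{Id}-A)x\rangle.
\]
Here $o$ is the marked atom, and the linear term is omitted if there is none.

For $S=T$ or $S=T_d$, with its own matrix $A$ and root $o$, put
\[
g(S)=\sum_{n\ge0}(A^n)_{oo},\qquad x^S_v=b\sum_{n\ge0}(A^n)_{vo}.
\]
The unmarked components contribute at most $0$ to $Q_W$. Restrict $x$ to the marked component and extend it by zero to the corresponding tree $S$. Completing the square gives
\begin{equation}\label{eq:square}
Q_W(x)\le b^2g(S)-\tfrac34\|x-x^S\|_2^2.
\end{equation}
The bounds on the weights also give $\|x^S\|_1\le4b/3<a_W/2$, and
\begin{equation}\label{eq:decay}
\begin{aligned}
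x_v^S&\ge b\theta^j&&\text{if $v$ has depth $j$ in $T$, or $v=z_j$},\\
x_v^S&\le2b\gamma^j&&\text{if $v$ has depth $j$ in $T_d$}.
\end{aligned}
\end{equation}

\subsection{The cuts}

For a row $w$, let $L_w$ be the graph on $V_0$ formed by the pairs that make an edge (E3) with $w$. Write $\top$ and $\bot$ for the atoms $1$ and $2$ of $V_0$. We impose one more local condition.
\begin{itemize}
\item[(C)] $L_w$ contains no triangle and no walk of length four from $\top$ to $\bot$.
\end{itemize}
For $v\in V_0\setminus\{\top,\bot\}$, the \emph{cell} $(w,v)$ is \emph{true} if $v\top\in L_w$, \emph{false} if $v\bot\in L_w$, and \emph{blank} otherwise. By (C) it cannot be both true and false.

A triangle-free graph on $V_0$ has total edge weight at most $a_{V_0}^2/4$, by the theorem of Motzkin and Straus \cite{MS}. If $(w,v)$ is blank, then (C) shows that one of $v\top$ and $v\bot$ can be added to $L_w$ without creating a triangle. Define
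\[
\Loss(x)=\min\{x_\top,x_\bot\}\sum_wx_{w_1}\cdots x_{w_{m+1}}\max\{x_v:(w,v)\text{ is blank}\},
\]
where an empty maximum is $0$, and $\Loss(x)=0$ if $\top$ or $\bot$ is absent. Collecting our bounds, for $a\in\Omega$ we have
\begin{equation}\label{eq:F}
p_G(x)\le F(G,a,x):=P(a)+\frac{r!\mu}2\sum_WQ_W(x)-r!\,\Loss(x).
\end{equation}
Here the polynomial $P(a)$ is the contribution of all possible edges (E4), plus
\[
\frac{r!\mu}2\sum_Wa_W^2+\frac{r!}4(a_{V_1}+a_Z)a_{V_2}\cdots a_{V_{m+1}}a_{V_0}^2.
\]

\subsection{The $\Phi$ function}

For a digit sequence $d$, set
\[
\Phi(d)=\max_{a\in\Omega}\Bigl(P(a)+\frac{r!\mu b^2}2\bigl((m+2)g(T)+g(T_d)\bigr)\Bigr).
\]
Finite words are regarded as sequences by appending zeros. Write $d|k$ for the word $d_0\dots d_{k-1}$, and put $\eps_k=\gamma^{2k}$. Let
\[
I=[\Phi(0,0,\dots),\Phi(D,D,\dots)].
\]
All values of $\Phi$ are $\phi+O(N^{-3})$. Thus $I\subset(0,1)$ and $\min I\ge\phi-\frac12N^{-5/2}$.

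\begin{lemma}\label{lem:phi}
\begin{enumerate}
\item[(i)] $\Phi$ is strictly increasing in each digit, and $\Phi(d)\le\Phi(d|k)+\eps_k$.
\item[(ii)] Every member of $I$ is a value of $\Phi$.
\item[(iii)] For a word $u$ of length $k$, one can compute $\Phi(u)$ within $\eps_k$ in time $k^{O(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The number $g(T_d)$ is the total weight of the closed walks at $z_0$. A closed walk that visits a leaf at $z_j$ with $j\ge k$ has length at least $2k+2$. As $r!\mu b^2\le1$, this proves (i).

Let $g_j$ be the value of $g$ for the subtree rooted at $z_j$. Let $s_j$ and $t_j$ be the weights of the bonds from $z_j$ to $z_{j+1}$ and to a leaf. Splitting closed walks at their returns to $z_j$ gives
\begin{equation}\label{eq:cf}
1/g_j=1-d_jt_j^2-s_j^2g_{j+1},\qquad g_j\ge1.
\end{equation}
Changing all digits after position $j$ from $0$ to $D$ increases $g_{j+1}$ by at least $Dt_{j+1}^2$. Moreover $s_j^2Dt_{j+1}^2\ge2(0.9)^4K^{-6}\ge t_j^2$. Hence, for every word $u$ and digit $e<D$,
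\[
\Phi(u,e+1,0,0,\dots)\le\Phi(u,e,D,D,\dots).
\]
So the interval $[\Phi(u),\Phi(u,D,D,\dots)]$ is covered by the corresponding intervals of the one-digit extensions of $u$. Choosing digits successively and using (i) proves (ii).

For (iii) we need only walks of length $O(k)$. Their total weight is a polynomial of degree $O(k)$ in the $3(B+1)$ bond weights, with coefficients of $O(k)$ bits. It is computed in polynomial time by expanding \eqref{eq:cf} and its analogue for $T$, which has only three different rooted subtrees. We then maximise a rational function of a fixed number of variables, as in Section 2.
\end{proof}

\subsection{The machine}

Fix $\alpha\in I$, polynomial-time computable in case (a) and $c$-certifiable in case (b). Given a word $u$ of length $k$, compute an approximation $\tilde\Phi$ of $\Phi(u)$ within $\eps_k$, and run the machine for $\alpha$ with precision $\eps_k$ to obtain $q\le\alpha$. Accept if $q\ge\tilde\Phi-2\eps_k$. The language $\cA$ so defined satisfies
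\begin{equation}\label{eq:gap}
\Phi(u)\le\alpha\ \Longrightarrow\ u\in\cA\ \Longrightarrow\ \Phi(u)\le\alpha+3\eps_k.
\end{equation}
It is decidable in polynomial time in case (a), and in nondeterministic time $O(K^{2ck})=O(B^{4ck})$ in case (b). For the latter case we use the following form of the PCP theorem.

\begin{theorem}[\cite{BGHSV}; see {\cite[Theorem 1.1]{BV}}]
Let a language be accepted in nondeterministic time $\tau=\tau(k)\ge k$. It has a verifier that runs in time polynomial in $k$ and $\log\tau$, uses $l=\log_2\tau+O(\log\log\tau)$ random bits, and has oracle access to a proof of $2^l$ bits. For an input in the language, some proof is always accepted. For any other input, every proof is rejected with probability at least $1/2$.
\end{theorem}

For $\cA$ and $k=12i$ we have $2^l\le B^{mi}$ when $i$ is large. Random strings and positions in the proof can then be encoded by $m$-tuples of numbers of depth $i$ in $T$.

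We define a deterministic machine $\mathsf M$ with one tape, infinite to the right. The tape initially holds a digit sequence $d'$ on one track and numbers $\rho_1,\dots,\rho_m$ on $m$ others, where $\rho_j$ is written as $\rho_j$ zeros followed by ones. The machine has $m$ movable markers and an oracle $Y:\mathbb N^m\to\{0,1\}$. In a query step it leaves the tape unchanged and enters the state \emph{yes} or \emph{no}, according to the value of $Y$ at the positions of the markers. These two states are entered in no other way.

In case (a), $\mathsf M$ tests $d'|12i$ for $i=1,2,\dots$, and rejects when it finds a word outside $\cA$. In case (b), it checks whether the $\rho_j$ have a common depth $i$ large enough for the encoding above. If so, it runs the verifier on $d'|12i$ with the random string $\rho$, reads the proof from $Y$, and rejects if the verifier does. Otherwise it stays idle.

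The test of $d'|12i$, including moving the markers, takes $B^ii^{O(1)}$ steps with several tapes, and at most the square of this, up to a constant, with one tape. So the following holds in both cases, with a single empty tuple $\rho$ when $m=0$.
\begin{itemize}
\item[(M1)] If all prefixes of $d'$ are in $\cA$, there is an oracle with which $\mathsf M$ rejects for no $\rho$.
\item[(M2)] If $i$ is large and $d'|12i\notin\cA$, then for every oracle at least half of the $B^{mi}$ tuples $\rho$ of depth $i$ make $\mathsf M$ reject within $B^{3i}/2$ steps.
\end{itemize}

We describe the runs by the usual tableaux. The predicate $\Dig_e(n)$ says that $d'_n=e$. For each symbol $\sigma$, a predicate $\mathrm{Tab}_\sigma(t,\rho,n)$ says that square $n$ holds $\sigma$ at time $t$ of run $\rho$; symbols include the markers, the head and its state. A \emph{rule} forbids a finite conjunction of predicates, negated predicates and equations $n=0$ or $n'=n+1$, whose variables range over $\mathbb N$. Finitely many rules express the following.
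\begin{enumerate}
\item Each position has exactly one digit, and each square has exactly one symbol.
\item At time $0$ we see the initial configuration for $d'$ and $\rho$. (Track $j$ has $1$ at $\rho_j$, has $0$ at $\rho_j-1$ if $\rho_j>0$, and never has $1$ followed by $0$.)
\item Each symbol at time $t+1$ follows from the three nearest symbols at time $t$, either answer being allowed at a query.
\item The rejecting state does not occur.
\item No two configurations, from the same or different runs, have their markers at the same positions and are in the states \emph{yes} and \emph{no} respectively.
\end{enumerate}
Only the last item involves more than one run.

\subsection{The forbidden subgraphs}

We now store the predicates in the cuts. Pad $\Dig_e$ with initial zeros, so that all predicates have $m+2$ arguments. Introduce auxiliary predicates $E_1,\dots,E_{m+1},E^+,E_Z$. Assign to all predicates distinct words over $\{1,\dots,B\}$, of a common length $h\ge2$.

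For a predicate $R$, a row $w$ and $v\in V_0$, the \emph{entry} $R(w;v)$ is the cell $(w,v')$, where $v'$ is reached from $v$ by taking children as prescribed by the word of $R$. Different pairs $(R,v)$ with $v\in T$ give different atoms $v'$. For a single atom $u$, the entry $R(u;v)$ refers to the row containing $u$ and, in each remaining place $j$, the marked atom of $V_j$.

The intended meaning of $E_j(u;v)$ is that $u\in V_j$ and $v$ have the same number. That of $E^+(u;v)$ is that $u\in V_1$ and $v$ is numbered $u+1$, and that of $E_Z(z;v)$ is that $z=z_v$. Say that $v'$ \emph{follows} $v$ if $E_1(u;v)$ and $E^+(u;v')$ are true for some $u$. We impose the following implications, by forbidding the premises to be true while the conclusion is false:
\begin{align*}
&E_j(0;0),&&E_j(u;v)\Rightarrow E_j(u.\ell;v.\ell)\quad(1\le\ell\le B),\\
&E^+(0;1),&&E_1(u;v)\Rightarrow E^+(u.\ell;v.(\ell+1))\quad(1\le\ell<B),\\
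&&&E^+(u;v)\Rightarrow E^+(u.B;v.1),\\
&E_Z(z_0;0),&&E_Z(z;v)\text{ and $v'$ follows $v$}\Rightarrow E_Z(z.1;v').
\end{align*}

Next we impose each rule of the tableau, with its variables ranging over atoms of $V_0$. The equation $n=0$ means that $n$ is marked, and $n'=n+1$ means that $n'$ follows $n$. The statement $R(n_1,\dots,n_{m+1},n_0)$ means that $R(w;n_0)$ is true for some $w\in V_1\times\dots\times V_{m+1}$ with all $E_j(w_j;n_j)$ true. Its negation means that $R(w;n_0)$ is false for some such $w$.

Finally we impose two conditions on the leaves, where $k_0$ is a large constant.
\begin{itemize}
\item[(L1)] If $E_Z(z;v)$ and $\Dig_e(v)$ are true, then $z$ has at most $e$ children of label $0$.
\item[(L2)] $\Phi(d|k_0)\le\alpha$.
\end{itemize}
Each forbidden situation is witnessed by the presence of boundedly many edges. For (L2) this uses the monotonicity of $\Phi$. So the conditions of this section define a local class $\cD$.

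\subsection{End of the proof}

\begin{lemma}\label{lem:lower}
$\lambda(\cD)\ge\alpha$.
\end{lemma}
\begin{proof}
Choose $d$ with $\Phi(d)=\alpha$ and a corresponding maximiser $a$. By \eqref{eq:gap} and (M1), the runs of $\mathsf M$ on $d'=d$ with a suitable oracle satisfy all the rules.

Place $T$ in each $V_j$ and $T_d$ in $Z$, truncated at a large depth, with weights $x^S$. Spread the remaining weight of each part evenly over many further atoms, with no bonds or marks. Take one vertex of each other colour. Include all edges (E4), all edges using mass sets, and all edges representing the bonds and marks of the trees.

Give the entries their intended truth values, and make those with no intended value false. Let each $L_w$ be a complete bipartite graph that separates $\top$ from $\bot$ and realises these values. The atoms of $V_0$ outside the tree occur in no entry and carry more than half of its weight. We use them to make the two sides almost equal in weight.

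All conditions hold, since the premises of an implication or a rule can be met only by atoms of the trees, where the entries are as intended. As the depth and the number of further atoms grow, $p_G(x)$ tends to $\Phi(d)$.
\end{proof}

\begin{lemma}\label{lem:upper}
If $k_0$ is large enough, then $F(G,a,x)\le\alpha$ for all $G\in\cD$, all $a\in\Omega$ and all non-negative vectors $x$ on the atoms.
\end{lemma}
\begin{proof}
Note that $x$ and $a$ are unrelated here. Take a counterexample with the fewest vertices, and let $d$ be its digit sequence. Implicit constants may depend on everything except $k_0$ and the counterexample.

By \eqref{eq:square} we have $\Phi(d)>\alpha$. Let $k=12i$ be the least multiple of $12$ with
\begin{equation}\label{eq:excess}
\Phi(d|k)>\alpha+3\eps_k.
\end{equation}
Then $k>k_0$ by (L2), so we may assume that $i$ is large. By minimality of $k$ and Lemma~\ref{lem:phi}, $\Phi(d)\le\alpha+4\eps_{k-12}$. Since $F>\alpha$, \eqref{eq:square} and \eqref{eq:F} give
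\begin{equation}\label{eq:close}
\|x-x^S\|_2=O(\gamma^{12i})\ \text{ in every part},\qquad\Loss(x)=O(\gamma^{24i}).
\end{equation}
By \eqref{eq:const}, $\theta^3>\gamma^{12}$. Hence, by \eqref{eq:decay}, for $j\le3i+h$ the atom $z_j$, and every vertex of depth $j$ in each copy of $T$, is present and has weight at least $b\theta^j/2$. Put $n=B^{3i}$. All numbers up to $n$ have depth at most $3i$.

No entry $R(u;v)$ with $u\in V_j$ and $u,v\le n$ is blank, since that would make $\Loss(x)$ at least a constant times $\theta^{6i}$. By induction, the implications make $E_j(t;t)$ true for $t\le n$, and $E^+(t;t+1)$ true for $t<n$. Therefore the tableau rules apply to all non-blank entries whose arguments are at most $n$. In particular the entries $\Dig_e$ define digits $d'_0,\dots,d'_n$, which we extend arbitrarily.

\begin{claim}
$d_j\le d_j'$ for all $j<k$.
\end{claim}
\begin{proof}
Suppose that $j<k$, that $z_j$ is present, and that $E_Z(z_j;j)$ is blank. The number $j$ has depth at most $\log_2(j+1)$. So the row of this entry contributes at least a constant times $x_{z_j}\theta^{\log_2(j+1)}$ to $\Loss(x)$.

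If $j\ge1$, deleting $z_j$ removes this contribution and decreases $Q_Z$ by at most $2x_{z_j}(Ax)_{z_j}$. By \eqref{eq:decay} and \eqref{eq:close} this is $O(x_{z_j}\gamma^j)$. If $j$ exceeds a suitable constant $j_0$, the deletion therefore does not decrease $F$, contrary to minimality. If $j\le j_0$, then $x_{z_j}\ge b\theta^{j_0}/2$. So $\Loss(x)$ is bounded below by a positive constant, contrary to \eqref{eq:close}.

Thus none of these entries is blank, and by induction they are all true. Now (L1) gives the claim when $z_j$ is present, and otherwise $d_j=0$.
\end{proof}

By the claim, \eqref{eq:excess} and \eqref{eq:gap}, we have $d'|k\notin\cA$. Call a tuple $\rho$ of depth $i$ \emph{clean} if no entry with row $(t,\rho)$ and last argument $v$, where $t,v\le n$, is blank. The tableau of a clean tuple describes the first $n/2$ steps of a run of $\mathsf M$, with some answers to its queries, and this run does not reject. By the last tableau rule, all these answers come from a single oracle. So by (M2) at least half of the tuples are not clean.

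Each such tuple has a row of its own that contributes at least a constant times $\theta^{mi+6i}$ to $\Loss(x)$. As $B\theta=1/32$, it follows that $\Loss(x)$ is at least a constant times
\[
B^{mi}\theta^{mi+6i}=(32^{-m}\theta^6)^i.
\]
For large $i$ this contradicts \eqref{eq:const} and \eqref{eq:close}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:int}]
The interval $I$ does not depend on $\alpha$, and is non-degenerate by Lemma~\ref{lem:phi}. If $G\in\cD$ and $p_G(x)>\alpha$, then $a\in\Omega$ by Lemma~\ref{lem:frame}, and \eqref{eq:F} contradicts Lemma~\ref{lem:upper}. With Lemma~\ref{lem:lower} this gives $\lambda(\cD)=\alpha$. By Lemma~\ref{lem:frame} the Colouring Principle applies, so $\alpha\in\Pf r$.
\end{proof}

\section{The global structure}

We now use Theorem~\ref{thm:local} to move the intervals of Proposition~\ref{prop:int}. Note that $0$ and $1$ belong to every $\Pf r$.

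\begin{proof}[Proof of Theorem~\ref{thm:fixed}(a)]
We argue as in \cite{LP2}. If the only non-zero coefficient is $c_{(3,r-3)}=\beta\in\Pf3$, then Theorem~\ref{thm:local} multiplies $\beta$ by a positive rational constant. So there is a non-degenerate interval $J\subset(0,1)$ whose polynomial-time computable members lie in $\Pf r$. The $n$-fold sum $\beta\oplus_r\dots\oplus_r\beta$ equals $1-(1-\beta)n^{1-r}$. The images of $J$ under these rational affine maps tend to $1$, and consecutive ones overlap when $n$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}(b)]
Let $r$ and $[\beta_0,\beta_1]\subset(0,1)$ be given by Proposition~\ref{prop:int}(b). We write $R$ for the target uniformity. By increasing $C$ we may assume that $R$ is large, since the range is otherwise empty. Put $S=R-r$ and
\[
p=\max_{0\le y\le1}\binom Rry^r(1-y)^S=\binom Rr\frac{r^rS^S}{R^R}.
\]
As $R\to\infty$, $p$ tends to $r^re^{-r}/r!\in(0,1)$. Let $\alpha\in[CR!/R^R,1)$ be $c$-certifiable.

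Suppose first that $\alpha<\beta_1p$. Adding an edge to an $S$-graph increases its Lagrangian by at most $S!/S^S$. Building a large clique edge by edge, as in \cite{P2}, therefore gives a Lagrangian in every closed interval of this length with left endpoint in $(0,1)$. We have $pS!/S^S=(r^r/r!)R!/R^R$. So, for suitable $C$, the interval $[\alpha/(\beta_1p),\alpha/(\beta_0p)]$ contains the Lagrangian $\xi$ of an $S$-graph. As $\xi$ is algebraic, $\beta=\alpha/(\xi p)\in[\beta_0,\beta_1]$ is $c$-certifiable. Hence $\beta\in\Pf r$, and $\alpha=\beta\xi p\in\Pf R$ by Theorem~\ref{thm:local}.

Now suppose that $\alpha\ge\beta_1p$. Put $\beta_*=(\beta_0+\beta_1)/2$ and $\eta=(1-\alpha)/(1-\beta_*p)$. Then $\eta$ is positive and bounded away from $1$, uniformly in $R$ and $\alpha$.

For $R/2\le s\le R$ consider
\[
f(n)=1-\lambda(K_n^s)=1-\prod_{l<s}(1-l/n),\qquad n\ge s.
\]
We have $f(s)>\eta$ and $f(n)\to0$. As a function of $1/n$ it is concave and vanishes at $0$, so $f(n+1)\ge f(n)\,n/(n+1)$. Hence there is a rational $\xi_s\in\Pf s$ with $(1-1/s)\eta\le1-\xi_s\le\eta$.

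Let $\Psi(\beta)$ be the maximum in Theorem~\ref{thm:local} for the coefficients
\[
c_{(r,S)}=\beta+\xi_S-\beta\xi_S,\qquad c_{(j,R-j)}=\xi_{\max\{j,R-j\}}\quad(j\ne r).
\]
Up to factors $1+O(1/R)$, the numbers $1-c_{(j,R-j)}$ equal $\eta(1-\beta)$ for $j=r$ and $\eta$ otherwise. Therefore
\[
1-\Psi(\beta)=(1+O(1/R))\,\eta\,(1-\beta p).
\]
For large $R$ this gives $\Psi(\beta_0)<\alpha<\Psi(\beta_1)$, so $\alpha=\Psi(\beta)$ for some $\beta\in(\beta_0,\beta_1)$. The function $\Psi$ is convex and polynomial-time computable, and $\Psi(\beta_0)<\Psi(\beta)$. So near $\alpha$ it has an increasing, Lipschitz and polynomial-time computable inverse. Thus $\beta$ is $c$-certifiable and lies in $\Pf r$. Theorem~\ref{thm:local} gives $\alpha\in\Pf R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Since $r!/r^r\to0$, Theorem~\ref{thm:fixed}(b) shows that (iii) implies (ii). Clearly (ii) implies (i).

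To see that (i) implies (iii) we use the standard approximation procedure \cite[Section 2]{K}. On input $k$, guess an $r$-graph $G$ on $n=r^22^{k+1}$ vertices. Test whether it belongs to the class $\cC_\alpha$ of Lemma~\ref{lem:lag}, which takes time $n^{O(1)}$. If it does, output $r!e(G)/n^r$ rounded down to $k+1$ binary digits, and otherwise output $0$. Every output is at most $\lambda(\cC_\alpha)=\alpha$. A member with at least $\alpha\binom nr$ edges gives an output of at least $\alpha-r^2/n-2^{-k-1}=\alpha-2^{-k}$.
\end{proof}

\section{Open problems}

\subsection{A fixed uniformity}

The theorem of Chen and Liu suggests that the constant in Theorem~\ref{thm:fixed}(b) can be removed for large $r$. Our construction does not achieve this, as its basic graphs have Lagrangian close to $1$.

\begin{problem}
For large $r$, does $\Pf r$ contain every algebraic number in $[r!/r^r,1]$?
\end{problem}

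For fixed $r$, the machine in the last proof guesses only $O(2^{rk})$ bits, although its running time depends on the family. An exact description of $\Pf r$ would presumably have to keep track of both resources.

\begin{problem}
Determine $\Pf3\cap[1-\delta,1]$ for some $\delta>0$.
\end{problem}

\subsection{A single forbidden hypergraph}

In \cite{LL,XY}, categorical products are used to replace certain finite families by single hypergraphs. We do not know whether they can be applied to all the families constructed here.

\begin{problem}
Is every certifiable number in $[0,1)$ the Tur\'an density of a single hypergraph?
\end{problem}

\end{document}
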